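\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}

\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\hP}{\widehat P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On recoverability of gapped ground spaces from weak local noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gapped phases of quantum matter are expected to survive weak noise acting on all sites at once. This expectation underlies both topological quantum memories and the theory of mixed-state phases, but the available proofs require commuting constraints or a description in terms of anyons. We derive it from the spectral gap. For every finite-range Hamiltonian in any dimension whose gapped ground space is locally indistinguishable, there is a noise threshold that does not depend on the system size. Below it, one circuit of polylogarithmic range undoes every weak local noise channel, coherent or not. For a unique ground state, the gap is the only assumption. The Hamiltonian may be frustrated, and nothing is required of its restrictions to subsystems. The proof balances the contraction of an iteration against the growth of ranks and supports that it causes.
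\end{abstract}

\section{Introduction}

Much of the interest in topological order stems from its presumed robustness against local noise~\cite{DKLP}. More recently, the same robustness has been taken as the starting point for a classification of mixed states, in which two states belong to one phase if quasi-local channels convert each into the other~\cite{CoserPG,FBAV,SZH}. Both subjects rely on the premise that weak decoherence does not take a gapped ground state out of its phase. Rigorous support for this premise has been confined to special models.

The best understood case is a ground space cut out by commuting local projections,
\[
 P=\prod_x \Pi_x,\qquad \Pi_x\Pi_y=\Pi_y\Pi_x .
\]
Error thresholds are known for the toric code~\cite{DKLP,Harrington}, for all topological stabilizer codes~\cite{BravyiHaah}, and for sparse stabilizer codes of sufficiently large distance~\cite{Gottesman,KovalevPryadko}. There are also thresholds for non-Abelian anyons, formulated in terms of their motion and fusion~\cite{DauphinaisPoulin,LyonsBrown,WoottonHutter}. On the side of mixed states, quasi-local recovery has been established for the dephased toric code~\cite{SZH} and for classical and commuting Pauli Gibbs states~\cite{ZhangGopalakrishnan}. It also follows from a finite Markov length~\cite{SangHsieh}, which then has to be verified for the model at hand. The threshold proofs use that syndromes can be measured without disturbing the code and that distant errors do not interact. Neither is true for a typical gapped Hamiltonian. Nor can one always pass to a commuting model in the same phase, as the example of a nonzero Hall conductance shows~\cite{KapustinFidkowski}.

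We consider an arbitrary finite-range Hamiltonian $H$ on $n$ sites with a gapped ground space. Given a noise channel $\cN$ that acts weakly everywhere, we ask for a channel $\cD$ with
\begin{equation}\label{eq:goal}
 \cD(\cN(\rho))\approx\rho\qquad\text{for all ground states }\rho .
\end{equation}
Recovery from damage to a \emph{single} small region has been studied for unique gapped ground states~\cite{KAAV}, for perturbed commuting codes~\cite{FHKK}, and for Gibbs states~\cite{ChenRouze,Yang}. Such statements do not yield~\eqref{eq:goal}. The buffer needed for one repair contains further errors, and a local repair is itself inexact, so that it introduces new errors at a positive density.

In this paper we prove~\eqref{eq:goal} for all noise below a constant strength. Besides the gap, we assume only that the ground states are locally indistinguishable in the sense of~\cite{BHM}, up to a length $L$. This condition is empty for a unique ground state, where $L=\infty$. The recovery is a circuit of range $R$ that does not depend on the noise, and its error is at most
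\[
 n\exp\bigl(-\min\{R,L\}^{c}\bigr),
\]
where $c>0$ depends only on the dimension; see Theorem~\ref{th:main}. We are not aware of an earlier threshold theorem under these hypotheses. They are of the same kind as in the recent two-dimensional area law~\cite{OpenAI}, in that only the full Hamiltonian is assumed to be gapped. No area law is used, and the dimension is arbitrary.

A related idea appears in Kressner and Uschmajew~\cite{KU}, who build on~\cite{ALV}. They approximate an implicitly given tensor by an iteration that contracts at a fixed rate and increases ranks by a bounded factor, and they obtain decay estimates by comparing the two rates. We make a similar comparison three times. The contraction of a spectral filter is set against the rank of an erased region (Lemma~\ref{lem:erasure}). The contraction of repeated tests is set against the spreading of an error (Lemma~\ref{lem:detect}). Finally, the decrease of the error from one decoding stage to the next is set against the increase in range (Theorem~\ref{th:abstract}). Hierarchical decoding goes back to~\cite{Gacs,Harrington,BravyiHaah}, and the expansion of coherent noise in the number of faults is familiar from~\cite{AGP}. The main new step is an induction over subcircuits that never has to identify where a fault occurred. This is what allows every step of the decoder to be approximate.

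The result concerns ideal recovery operations. Faulty measurements, which several of the cited works tolerate for their models, are not treated, and we do not claim that the recovery can be computed efficiently.

Section~\ref{sec:abstract} derives a threshold from three properties of an abstract subspace. Section~\ref{sec:gapped} verifies them for gapped ground spaces. Section~\ref{sec:unique} draws the consequences for decohered ground states.

\section{Recovery by iterations with finite range growth}\label{sec:abstract}

This section makes no reference to a Hamiltonian. We first fix the language of circuits and then show how the correction of finitely many errors can be iterated.

\subsection{Circuits and noise}

Let $\Lambda$ be a finite metric space with $n$ sites whose closed balls satisfy
\begin{equation}\label{eq:growth}
 |B_r(x)|\le \nu r^D\qquad (r\ge1)
\end{equation}
for some $\nu\ge1$ and an integer $D\ge1$. Subsets of $\mathbb Z^D$ and discrete tori are examples. We write $X^{+r}=\{y:\dist(y,X)\le r\}$. Each site carries a qudit $\mathbb C^d$. The \emph{Weyl operators} on $X$ are the $d^{2|X|}$ tensor products of generalized Pauli matrices. They are unitary and, up to phases, closed under products and adjoints. Any operator on the qudits in $X$ and some further system has an expansion
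\begin{equation}\label{eq:weyl}
 O=\sum_W W\otimes O_W,\qquad \|O_W\|\le\|O\|,
\end{equation}
since $O_W=d^{-|X|}\tr_X(W^*O)$.

Sites may also carry finite-dimensional ancillas, which start in a state $\ket0$. An operator is \emph{supported} in $X$ if it acts only on qudits and ancillas at sites of $X$. A \emph{gate} is a unitary with a specified support. A \emph{circuit} is a sequence of layers, each consisting of gates with disjoint supports. The width of a layer is the largest diameter of these supports, but at least one, and the \emph{range} of the circuit is the sum of the widths. A circuit defines a channel on the qudits by discarding the ancillas at the end.

For a set $\cS$ of gates in a circuit, $U_\cS$ denotes their product in time order. We call $\cS$ \emph{closed} if, along with any gate, it contains all later gates whose supports meet the support of that gate. Intersections of closed sets are closed. The \emph{future} $\cF(X)$ of $X\subseteq\Lambda$ is the smallest closed set containing all gates that meet $X$. The following facts will be used repeatedly.
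\begin{enumerate}[(C1)]
\item Let the range be at most $\ell$. If $O$ is supported in $X$, then $U_\cS OU_\cS^*$ and $U_\cS^*OU_\cS$ are supported in $X^{+\ell}$, and so are the gates of $\cF(X)$. At most $\ell|X|$ gates meet $X$.
\item If $\cS\subseteq\cS'$ and $\cS$ is closed, then $U_{\cS'}=U_\cS U_{\cS'\setminus\cS}$. Indeed, a gate in $\cS$ is disjoint from every later gate outside $\cS$.
\item For every operator $V$ we have $\|U_\cS V-V\|\le\sum_{G\in\cS}\|(G-I)V\|$, by telescoping.
\end{enumerate}
All three remain valid if the gates are replaced by contractions, apart from the statement on conjugation.

A \emph{$(b,p)$-noise} is a composition of channels on the qudits, arranged in layers like a circuit of range at most $b$, each of which differs from the identity by at most $p$ in the diamond norm. This covers weak depolarization, amplitude damping, and coherent rotations, as well as their short-range correlated versions. We use the continuity of Stinespring dilations~\cite{KSW}: two channels at diamond distance $p$ have dilations at operator distance at most $\sqrt p$. Hence a $(b,p)$-noise is implemented by a circuit of range at most $b$ in which each gate $G$ has its own ancilla and satisfies
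\begin{equation}\label{eq:noise}
 \|(G-I)(I\otimes\ket0)\|\le\sqrt p .
\end{equation}

\subsection{The iteration}

Let $P\ne0$ be an orthogonal projection on the qudits. We put $\omega(O)=\tr(PO)/\tr P$ and $\hP=P\otimes\ket0\bra0$, where the second factor refers to all ancillas. The following properties involve a length $L\in[1,\infty]$, constants $\kappa,s_0\ge1$, and an integer $\alpha\ge1$.

\begin{enumerate}[(i)]
\item \emph{Local indistinguishability:} Every operator $O$ on the qudits in a ball of radius $L$ satisfies
\begin{equation}\label{A0}\tag{A0}
 \|POP-\omega(O)P\|\le e^{-L}\|O\| .
\end{equation}
\item \emph{Local projections:} Let $s_0\le s\le L/\kappa$, and let $X$ be a set of at most $s$ sites in a ball of radius $L$. Then there is an orthogonal projection $Q$ on the qudits in $X^{+\kappa s}$ such that, for all $O$ on the qudits in $X$,
\begin{equation}\label{A1}\tag{A1}
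 \|(I-Q)P\|\le e^{-s},\qquad \|QOQ-\omega(O)Q\|\le e^{-s}\|O\| .
\end{equation}
\item \emph{Finite range growth:} For each integer $m\ge s_0$ with $m^\alpha\le L$ there is a circuit $\cU_m$ of range at most $m^\alpha$ with
\begin{equation}\label{A2}\tag{A2}
 \|(G-I)\hP\|\le e^{-m},\qquad \|(I-P)\,U_{\cF(S)}E\,\hP\|\le e^{-m}.
\end{equation}
Here $G$ is any gate of $\cU_m$, $S$ is any set of at most $m$ sites, and $\cF(S)$ is its future in $\cU_m$. The operator $E$ is any contraction on the qudits in $S$ and on an auxiliary system that $\cU_m$ does not touch.
\end{enumerate}

Property~\eqref{A2} only deals with $m$ errors in the whole system, whereas noise produces a number proportional to $n$. The next theorem bridges this difference.

\begin{theorem}\label{th:abstract}
Assume \eqref{A0}--\eqref{A2} and let $b\ge1$. There are $c>0$, depending only on $D$ and $\alpha$, and $p_*,R_*>0$, depending only on $\nu,D,d,b,\kappa,s_0,\alpha$, with the following property. For every finite $R$ with $\min\{R,L\}\ge R_*$ there is a channel $\cD_R$, implemented by a circuit of range at most $R$, such that
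\begin{equation}\label{eq:main}
 \bigl\|\tr_{\Lambda\setminus X}\bigl(\cD_R(\cN(\rho))-\rho\bigr)\bigr\|_1\le|X|\exp\bigl(-\min\{R,L\}^c\bigr)
\end{equation}
for all $X\subseteq\Lambda$, all $(b,p)$-noises $\cN$ with $p\le p_*$, and all states $\rho=P\rho P$. The state $\rho$ may include a reference system, which is retained in~\eqref{eq:main}.
\end{theorem}

\begin{proof}
Put $\beta=D^2+2D+2$ and $\gamma=\alpha\beta+1$. Starting from an integer $\ell_0\ge b$, define
\[
 \ell_{k+1}=\ell_k^{\gamma},\qquad \eta_k=\exp\bigl(-\ell_k^{1/\gamma}\bigr).
\]
We take $\ell_0$ so large, in terms of $\nu,D,d,\kappa,s_0,\alpha$, that the numerical inequalities below hold for all $\ell\ge\ell_0$. Only indices $k$ with $\ell_k^\gamma\le L$ are considered. Let $\cC_0$ be the circuit implementing the noise. Let $\cC_{k+1}$ consist of $\cC_k$ followed by $\cU_m$ with $m=\ell_k^\beta$, acting on new ancillas. Then $\cC_k$ has range at most $\ell_k$. We will prove by induction that
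\begin{equation}\label{eq:Hk}
 \|(I-P)U_\cS\hP\|\le\eta_k\quad\text{for all closed }\cS\subseteq\cC_k\text{ supported in a ball of radius }4\ell_k .
\end{equation}
For $k=0$ such a set has at most $\nu4^D\ell_0^{D+1}$ gates. Thus~\eqref{eq:Hk} follows from (C3) and~\eqref{eq:noise} if we define $p_*$ by $\nu4^D\ell_0^{D+1}\sqrt{p_*}=\eta_0$.

\medskip\noindent\emph{Step 1: Removing one gate.}
Assume~\eqref{eq:Hk} and write $\ell=\ell_k$, $\eta=\eta_k$. Let $\cS\subseteq\cC_k$ be a nonempty closed set of \emph{any} size. Choose a gate $G$ from the earliest layer occurring in $\cS$ and a site $x$ in its support. The set $\cS_0=\cS\setminus\{G\}$ is again closed. We claim that
\begin{equation}\label{eq:onegate}
 \|U_\cS\hP-(g+t)U_{\cS_0}\hP\|\le2e^{-\ell^2},\qquad \|g\|\le1,\qquad\|t\|\le6\eta,
\end{equation}
where $g$ acts only on ancillas and $t$ is supported in $B_{\ell^{D+2}}(x)$. Neither operator acts on ancillas other than those of $\cC_k$.

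Let $X=B_{3\ell}(x)$, $\cT=\cS\cap\cF(X)$, and $\cT_0=\cT\setminus\{G\}$. The sets $\cT$ and $\cT_0$ are closed and supported in $B_{4\ell}(x)$, so~\eqref{eq:Hk} applies to both. By (C2), $U_{\cS_0}=U_{\cT_0}U_{\cS\setminus\cT}$, and the gates of $\cS\setminus\cT$ are disjoint from $X$. Therefore
\[
 G':=U_{\cS_0}GU_{\cS_0}^*=U_{\cT_0}GU_{\cT_0}^*
\]
is supported in $B_{2\ell}(x)$ and satisfies $U_\cS=G'U_{\cS_0}$ and $U_\cT=G'U_{\cT_0}$. Define $g=(\omega\otimes\mathrm{id})(G')$, a contraction on the ancillas in $B_{2\ell}(x)$. By~\eqref{eq:weyl} and~\eqref{A0},
\[
 \|P(G'-g)P\|\le d^{2\nu(2\ell)^D}e^{-L}\le\eta .
\]
The operator $O=U_{\cT_0}^*(G'-g)U_{\cT_0}$ is supported in $X$ and hence commutes with $U_{\cS\setminus\cT}$. This gives
\begin{equation}\label{eq:split}
 U_\cS=gU_{\cS_0}+U_{\cS_0}O .
\end{equation}
With $V=U_{\cT_0}\hP$, and since $g$ commutes with $P$,
\[
 (G'-g)V=(I-P)G'V-g(I-P)V+PG'(I-P)V+P(G'-g)PV .
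\]
Each of the four terms has norm at most $\eta$, the first three by~\eqref{eq:Hk}. Thus $\|O\hP\|\le4\eta$.

So far $O$ is small only on the range of $\hP$. To obtain an operator of small norm, apply~\eqref{A1} to $X$ with $s=\ell^{D+1}$. Let $\Pi$ project the ancillas of $\cC_k$ in $X$ onto $\ket0$, and let $M=\bra0O^*O\ket0$ be the corresponding compression to the qudits in $X$. We have $\|M\|\le4$ and $\omega(M)\le\|PMP\|=\|O\hP\|^2$. Consequently,
\[
 \|O\Pi Q\|^2=\|QMQ\|\le16\eta^2+4e^{-s}\le(6\eta)^2,\qquad \|O\hP-O\Pi Q\hP\|\le2e^{-s}.
\]
The operator $t=U_{\cS_0}O\Pi QU_{\cS_0}^*$ is supported within distance $4\ell+\kappa s\le\ell^{D+2}$ of $x$, and~\eqref{eq:onegate} follows from~\eqref{eq:split}.

\medskip\noindent\emph{Step 2: The induction step.}
Write $\ell'=\ell_{k+1}$ and $m=\ell^\beta$. Let $\cS\subseteq\cC_{k+1}$ be closed and supported in $B_{4\ell'}(y)$. The set $\cS'=\cS\cap\cC_k$ is closed in $\cC_k$ and consists of $N\le\nu4^D\ell'^{\,D+1}$ gates. Since $N$ is polynomially bounded in $\ell$, we have $6N\eta\le e^{-2}$. Removing the gates one at a time by~\eqref{eq:onegate} yields
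\[
 \bigl\|U_{\cS'}\hP-(g_1+t_1)\cdots(g_N+t_N)\hP\bigr\|\le2N(1+6\eta)^Ne^{-\ell^2}\le4Ne^{-\ell^2}.
\]
Expand the product. The norms of the terms containing exactly $j$ factors $t_i$ add up to at most $e^{-2j}/j!$. Discarding the terms with $j\ge\ell$, we obtain
\begin{equation}\label{eq:faults}
 \Bigl\|U_{\cS'}\hP-\sum_iE_i\hP\Bigr\|\le4Ne^{-\ell^2}+2e^{-2\ell},\qquad\sum_i\|E_i\|\le2 .
\end{equation}
The factors $g_i$ do not act on qudits. Hence each $E_i$ acts on the qudits of a set $S_i\subseteq B_{5\ell'}(y)$ with $|S_i|\le\ell\cdot\nu\ell^{D(D+2)}\le m$, and otherwise only on ancillas of $\cC_k$.

Let $\cW$ be the future of $B_{5\ell'}(y)$ in the last stage $\cU_m$. It contains $\cS\setminus\cS'$ and the future $\cF(S_i)$ of every $S_i$ in that stage, and $|\cW|\le\nu6^D\ell'^{\,D+1}$. By (C2),
\[
 U_\cW U_{\cS'}=U_\cS U_{\cW\setminus\cS},\qquad U_\cW E_i=U_{\cF(S_i)}E_i\,U_{\cW\setminus\cF(S_i)} .
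\]
By (C3) and the first part of~\eqref{A2}, the rightmost factor in each identity changes $\hP$ by at most $|\cW|e^{-m}$. Together with~\eqref{eq:faults} and the second part of~\eqref{A2}, this shows that
\[
 \|(I-P)U_\cS\hP\|\le4Ne^{-\ell^2}+2e^{-2\ell}+(3|\cW|+2)e^{-m}\le e^{-\ell}=\eta_{k+1}.
\]
The induction is complete.

\medskip\noindent\emph{Step 3: Eliminating the number of stages.}
Set $R_*=\ell_0^\gamma$ and let $k$ be the largest index with $\ell_k^\gamma\le\min\{R,L\}$. Again write $\ell=\ell_k$. Let $\cD_R$ be the channel implemented by the stages of $\cC_k$ that follow $\cC_0$. It does not depend on $\cN$.

Given $X$, let $\cT=\cF(X^{+\ell})$ in $\cC_k$. By (C1) and (C2), the gates outside $\cT$ have no influence on the output state of $X$ and the reference system. Moreover, $|\cT|\le\nu2^D\ell^{D+1}|X|$. Estimate~\eqref{eq:onegate} implies $\|U_\cS\hP-gU_{\cS_0}\hP\|\le8\eta_k$, and repeated application gives
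\[
 \|U_\cT\hP-P\otimes\ket\xi\bra0\|\le\varepsilon:=8|\cT|\eta_k
\]
for an ancilla vector $\xi$ with $1-\varepsilon\le\|\xi\|\le1$. Applying this to a purification of $\rho$ bounds the left-hand side of~\eqref{eq:main} by $4\varepsilon\le|X|\exp(-\ell^{1/(2\gamma)})$. The maximality of $k$ means that $\ell^{\gamma^2}>\min\{R,L\}$, so~\eqref{eq:main} holds with $c=1/(2\gamma^3)$.
\end{proof}

Note that the expansion~\eqref{eq:faults} is derived anew at each stage from the actual circuit, and only to the accuracy needed at that stage. The inaccuracies of the earlier stages are absorbed in the operators $t_i$ together with the original noise. No separate account of them has to be kept.

\section{Gapped Hamiltonians with locally indistinguishable ground states}\label{sec:gapped}

We now consider
\begin{equation}\label{eq:H}
 H=\sum_{x\in\Lambda}h_x,\qquad h_x=h_x^*\text{ supported in }B_1(x),\qquad\|h_x\|\le1 .
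\end{equation}
Any bounded finite-range interaction takes this form after rescaling the metric and the energy. Let $E_0$ be the lowest eigenvalue of $H$, and let $P$ be a spectral projection such that
\begin{equation}\label{eq:gap}
 \|(H-E_0)P\|\le e^{-L},\qquad (H-E_0)(I-P)\ge\Delta(I-P)
\end{equation}
for some $0<\Delta\le1$. We assume~\eqref{A0} and will deduce~\eqref{A1} and~\eqref{A2}. The first condition in~\eqref{eq:gap} is mild: summing~\eqref{A0} over the terms $h_x$ gives it with $L$ replaced by $L-\log(2n)$.

Throughout this section, $C$ denotes constants that depend only on $\nu,D,d,\Delta$, and the parameters $s$ and $m$ are assumed to exceed such a constant $s_0$. We write $\poly(m)$ for a quantity bounded by $Cm^a$, with $a$ depending only on $D$.

Let $O(t)=e^{itH}Oe^{-itH}$, and let $\EE_Y$ be the normalized partial trace over the complement of $Y$. The Lieb--Robinson bound~\cite{NOS}, combined with averaging over unitaries as in~\cite{BHV}, states that
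\begin{equation}\label{eq:LR}
 \|O(t)-\EE_YO(t)\|\le C|X|\,\|O\|\,(e^{v|t|}-1)\,e^{-r}
\end{equation}
whenever $O$ is supported in $X$ and $Y\supseteq X^{+r}$. The velocity $v$ depends only on $\nu$ and $D$. It is convenient to use also the evolution $\bar O(t)$ generated by $\bar H=(H-E_0)(I-P)$, whose kernel is exactly the range of $P$. By~\eqref{eq:gap},
\begin{equation}\label{eq:bar}
 \|\bar O(t)-O(t)\|\le2|t|e^{-L}\|O\| .
\end{equation}

\subsection{Local projections and erasures}

The first lemma is a quantitative version of the excision of pure states~\cite{AAP}. Its proof combines the filter of Hastings and Koma~\cite{HastingsKoma} with the Knill--Laflamme construction~\cite{KnillLaflamme}, in an approximate form as in~\cite{BenyOreshkov}. The filter contracts exponentially with the distance, and this has to outweigh the dimension $d^{2|X|}$ of the space of errors.

\begin{lemma}\label{lem:erasure}
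Property~\eqref{A1} holds with $\kappa=(v^2\Delta^{-2}+2)(4\log d+8)$. For $X$ and $s$ as in~\eqref{A1}, there is moreover an isometry $V_X$, which acts on the qudits in $X^{+\kappa s}$ and appends an ancilla, such that
\begin{equation}\label{eq:erasure}
 \|V_XWP-P\otimes\xi_W\|\le e^{-s}
\end{equation}
for every Weyl operator $W$ on $X$ and a suitable unit vector $\xi_W$.
\end{lemma}

\begin{proof}
Put $u=(4\log d+8)s\le L/2$, $\sigma^2=u/\Delta^2$, and $Y=X^{+\kappa s}$. For $O=W-\omega(W)I$ define
\[
 \Phi=\frac1{\pi i}\int_0^\infty e^{-t^2/(4\sigma^2)}\,\frac{\bar O(t)-\bar O(-t)}{t}\,dt .
\]
In an eigenbasis of $\bar H$, this multiplies the entry $O_{jk}$ by $\erf(\sigma(\bar E_j-\bar E_k))$. Hence $(O-\Phi)P=(I-\erf(\sigma\bar H))OP$ and $P(O+\Phi)=PO(I-\erf(\sigma\bar H))$. By~\eqref{A0}, the gap, and $1-\erf(z)\le e^{-z^2}$ for $z\ge0$, both have norm at most $3e^{-u}$. From~\eqref{eq:LR} and~\eqref{eq:bar} we get
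\[
 \|\Phi-\EE_Y\Phi\|\le C|X|\sigma e^{v^2\sigma^2-\kappa s}+C\sigma e^{-L}\le Cse^{-u}.
\]
With $a_W=(O-\EE_Y\Phi)/2$ and $b_W=(O+\EE_Y\Phi)/2$, both supported in $Y$, it follows that
\[
 W-\omega(W)I=a_W+b_W,\qquad \|a_WP\|,\ \|Pb_W\|\le\varepsilon:=Cse^{-u}.
\]

Let $N=d^{2|X|}\le d^{2s}$ and $\Sigma=\sum_W(a_W^*a_W+b_Wb_W^*)$. Let $Q$ be the spectral projection of $\Sigma$ for the interval $[0,\varepsilon]$. Since $\|P\Sigma P\|\le2N\varepsilon^2$, we have $\|(I-Q)P\|\le\sqrt{2N\varepsilon}$. Also $\|a_WQ\|\le\sqrt\varepsilon$ and $\|Qb_W\|\le\sqrt\varepsilon$, so that
\begin{equation}\label{eq:QWQ}
 \|QWQ-\omega(W)Q\|\le2\sqrt\varepsilon .
\end{equation}
The choice of $u$ gives $N\sqrt\varepsilon\le\sqrt{Cs}\,e^{-4s}$, and~\eqref{A1} follows from~\eqref{eq:weyl}.

For the second claim we work in the space $\mathcal H_Y$ of the qudits in $Y$. Consider the map $\Theta=\sum_WWQ\otimes\bra W$ from $\mathcal H_Y\otimes\mathbb C^N$ to $\mathcal H_Y$ and the positive semidefinite matrix $M=(\omega(W^*W'))_{W,W'}$. By~\eqref{eq:QWQ}, $\|\Theta^*\Theta-Q\otimes M\|\le2N\sqrt\varepsilon$. The inequality $\|\sqrt A-\sqrt B\|\le\|A-B\|^{1/2}$ for $A,B\ge0$ \cite[Thm.~X.1.1]{Bhatia} therefore shows that $|\Theta|$ is within $(2N\sqrt\varepsilon)^{1/2}$ of $Q\otimes\sqrt M$. Take the polar decomposition $\Theta=V_0|\Theta|$ and define the isometry
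\[
 V_X=V_0^*\oplus(I-V_0V_0^*)\colon\ \mathcal H_Y\to\mathcal H_Y\otimes(\mathbb C^N\oplus\mathbb C).
\]
It satisfies $V_XWQ=|\Theta|(I\otimes\ket W)$. With the unit vector $\xi_W=\sqrt M\ket W$, the left-hand side of~\eqref{eq:erasure} is thus at most $(2N\sqrt\varepsilon)^{1/2}+2\sqrt{2N\varepsilon}\le e^{-s}$.
\end{proof}

\subsection{Detection by a contracting iteration}

Lemma~\ref{lem:erasure} repairs errors whose location is known. We next construct tests that either locate an error or remove it. Fix $m$ and put
\[
 s=m^2,\qquad\sigma^2=3s/\Delta^2,\qquad w=(6v^2\Delta^{-2}+8)s .
\]
We suppose that $L\ge4s$. Following Hastings~\cite{Hastings}, we average the terms of $H$ in time:
\[
 \tilde h_x=\frac1{2\sqrt\pi\sigma}\int_{\mathbb R}e^{-t^2/(4\sigma^2)}h_x(t)\,dt,\qquad\sum_x\tilde h_x=H .
\]
The same average of $\bar h_x(t)P$ equals $e^{-\sigma^2\bar H^2}h_xP$. Hence~\eqref{A0},~\eqref{eq:gap}, and~\eqref{eq:bar} give the first of the estimates
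\begin{equation}\label{eq:htilde}
 \|(\tilde h_x-\omega(h_x))P\|\le Ce^{-3s},\qquad\|\tilde h_x-\EE_{B_r(x)}\tilde h_x\|\le Ce^{-r/2}\quad(r\ge w).
\end{equation}
The second follows from~\eqref{eq:LR} and $v^2\sigma^2\le w/2$. The Hermitian operator $k_x=\EE_{B_w(x)}\tilde h_x-\omega(h_x)$ satisfies $\|k_x\|\le2$ and $\|k_xP\|\le e^{-2s}$. Its spectral projection $\Pi_x$ for $[-e^{-s},e^{-s}]$ is supported in $B_w(x)$, and
\begin{equation}\label{eq:Pi}
 \|(I-\Pi_x)P\|\le e^{-s},\qquad k_x\le2(I-\Pi_x)+e^{-s}I .
\end{equation}

These projections detect local excitations. Let $\psi=P\psi$ be a unit vector, let $A$ be a contraction supported in a nonempty set $X$, and let $\phi=A\psi$. Then
\begin{equation}\label{eq:energy}
 \Delta\|(I-P)\phi\|^2\le2\sum_{x\in X^{+w}}\|(I-\Pi_x)\phi\|^2+C|X^{+w}|e^{-s}.
\end{equation}
To see this, observe that by~\eqref{eq:gap} the left-hand side is at most
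\[
 \langle\phi,(H-E_0)\phi\rangle\le\operatorname{Re}\sum_x\langle\phi,[\tilde h_x,A]\psi\rangle+e^{-L}.
\]
For $x\notin X^{+w}$, the commutator has norm at most $Ce^{-\dist(x,X)/2}$ by~\eqref{eq:htilde}. In view of~\eqref{eq:growth}, these terms add up to at most $C|X|e^{-w/4}$. For $x\in X^{+w}$, the summand differs from $\langle\phi,k_x\phi\rangle$ by at most $Ce^{-2s}$, and~\eqref{eq:Pi} applies. In particular, the error in~\eqref{eq:energy} does not depend on $n$.

A \emph{test} at $x$ is the gate
\[
 \Pi_x\otimes I+(I-\Pi_x)\otimes(\ket1\bra0+\ket0\bra1)
\]
with support $B_w(x)$, whose second factor acts on a new \emph{flag} qubit at $x$. Each such ball meets at most $\chi=\lceil\nu(2w)^D\rceil$ of them, itself included. By greedy coloring, one test at every site can therefore be arranged in $\chi$ layers. The \emph{test circuit} repeats this sweep $T=\lceil3\chi^2s/\Delta\rceil$ times. Its range is at most $r_1=2w\chi T=\poly(m)$.

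\begin{lemma}\label{lem:detect}
Let $W$ be a Weyl operator on a nonempty set $S$ of at most $m$ sites in a ball of radius $L$. Let $K_S$ be the time-ordered product of the projections $\Pi_x$ of all tests in $\cF(S)$. Then
\[
 \|K_SWP-\omega(W)P\|\le e^{-s/3}.
\]
\end{lemma}

\begin{proof}
Let $Y=S^{+(r_1+w)}$, and let $K$ be the product of the $\Pi_x$ with $x\in Y$, in the order of one sweep. We need the detectability lemma~\cite{AALV} in the form of~\cite{AAV}:
\begin{equation}\label{eq:DL}
 \sum_{x\in Y}\|(I-\Pi_x)K\phi\|^2\le\chi^2\bigl(\|\phi\|^2-\|K\phi\|^2\bigr)\qquad\text{for all }\phi .
\end{equation}
For completeness, apply the factors of $K$ to $\phi$ one after another, and let $\delta_y$ be the norm of the part removed by $\Pi_y$. The norm of the component in the kernel of $\Pi_x$ is zero just after $\Pi_x$ is applied. Afterwards it grows only when some $\Pi_y$ overlapping $\Pi_x$ is applied, and then by at most $\delta_y$. The Cauchy--Schwarz inequality and $\sum_y\delta_y^2=\|\phi\|^2-\|K\phi\|^2$ give~\eqref{eq:DL}.

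Let $\psi=P\psi$ be a unit vector, and consider the iteration
\[
 \phi_0=W\psi,\qquad\phi_j=K\phi_{j-1},\qquad u_j=\|(I-P)\phi_j\|^2\qquad(j\le T).
\]
We write $\varepsilon$ for quantities bounded by $\poly(m)e^{-s}$. By (C2), the projections in $K^jW$ that do not belong to $\cF(S)$ can be moved to the right of $W$. By (C3) and~\eqref{eq:Pi}, omitting them changes $\phi_j$ by $\varepsilon$. Thus $\|\phi_j-A_j\psi\|\le\varepsilon$ for a contraction $A_j$ supported in $S^{+r_1}$, where $A_T=K_SW$. Estimate~\eqref{eq:Pi} also gives $\|P\phi_j-P\phi_{j-1}\|\le\varepsilon$. Applying~\eqref{eq:energy} to $A_j\psi$ and then~\eqref{eq:DL}, we find
\[
 \Delta u_j\le2\chi^2\bigl(\|\phi_{j-1}\|^2-\|\phi_j\|^2\bigr)+\varepsilon\le2\chi^2(u_{j-1}-u_j)+\varepsilon .
\]
Hence $u_j\le qu_{j-1}+\varepsilon$ with $q=1-\Delta/(3\chi^2)$. Since $q^T\le e^{-s}$, we obtain $u_T\le\varepsilon$. Finally, $P\phi_T$ is within $\varepsilon$ of $PW\psi$, which is within $e^{-L}$ of $\omega(W)\psi$ by~\eqref{A0}. The total error is at most $\poly(m)e^{-s/2}\le e^{-s/3}$.
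\end{proof}

\subsection{Correction of finitely many errors}

It remains to follow the tests by repairs around the raised flags.

\begin{lemma}\label{lem:finite}
Property~\eqref{A2} holds with an exponent $\alpha$ that depends only on $D$.
\end{lemma}

\begin{proof}
Define the following quantities, all of which are $\poly(m)$:
\[
 r_2=2mr_1,\quad n_1=\lceil m\nu r_1^D\rceil,\quad n_2=\lceil n_1\nu r_2^D\rceil+n_1T,\quad s'=n_2^2,\quad\lambda=2(r_2+\kappa s').
\]
By the \emph{$r$-components} of a set we mean its classes under chains with steps of length at most $r$. Call a site \emph{marked} if one of its flags is raised.

For each site $y$ we introduce a repair gate, controlled by the flags and equipped with its own ancilla. Suppose that $y$ is the first element, in a fixed ordering of $\Lambda$, of a $\lambda$-component $Z$ of the marked sites with $|Z|\le n_1$. Then the gate applies a unitary extension of the isometry $V_X$ from Lemma~\ref{lem:erasure}, for $X=Z^{+r_2}$ and with $s'$ in place of $s$. Otherwise it acts as the identity. The condition can be decided from the flags in $B_{\lambda n_1}(y)$, and this ball also contains the support of $V_X$. We take it as the support of the gate.

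Greedy coloring arranges the repair gates in $\poly(m)$ layers. Let $\cU_m$ be the test circuit followed by these layers. Its range is $\poly(m)$, and hence at most $m^\alpha$ for a suitable $\alpha=\alpha(D)$ and $m\ge s_0$. In particular, $L\ge m^\alpha$ implies all conditions on $L$ required by Lemmas~\ref{lem:erasure} and~\ref{lem:detect} in this proof.

A repair gate fixes $\hP$, and a test changes it by at most $\sqrt2e^{-s}\le e^{-m}$. This is the first part of~\eqref{A2}. By~\eqref{eq:weyl}, the second part follows if we show
\begin{equation}\label{eq:weylcase}
 \|(I-P)U_{\cF(S)}W\hP\|\le d^{-2m}e^{-m}
\end{equation}
for all Weyl operators $W$ on $S$.

Let $S_i$ be the $2r_1$-components of $S$, and write $W=\prod_iW_i$ accordingly. The sets $S_i^{+r_1}$ are disjoint and have diameter at most $r_2$. The tests in $\cF(S)$ therefore split into groups with disjoint supports, one for each $i$. Applying $W_i$ and then the $i$th group, with its flags initially in the state $\ket0$, is an isometry
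\[
 J_i=K_{S_i}W_i\otimes\ket0+J_i^\perp ,
\]
where $J_i^\perp$ is the part in which some flag is raised. Put $J_i'=\omega(W_i)I\otimes\ket0+J_i^\perp$. Then $\|J_i'\|\le2$, and $\|(J_i-J_i')P\|\le e^{-s/3}$ by Lemma~\ref{lem:detect}. Operators with different $i$ commute, so that
\begin{equation}\label{eq:replace}
 \Bigl\|\prod_iJ_iP-\prod_iJ_i'P\Bigr\|\le m2^me^{-s/3}.
\end{equation}

Write $\prod_iJ_i'=\sum_fA_f\otimes\ket f$, where $f$ runs over the flag patterns. There are at most $2^{n_1T}\le2^{n_2}$ patterns, and each marks at most $n_1$ sites. Every $A_f$ is a contraction. It acts only on those $S_i^{+r_1}$ that contain a marked site, because the other groups contribute scalars.

Fix $f$, let $Z_j$ be the $\lambda$-components of its marked sites, and put $X_j=Z_j^{+r_2}$. Then $A_f$ is supported in $\bigcup_jX_j$, a set of at most $n_2$ sites. A repair gate that is triggered by $f$ overlaps a test in $\cF(S)$ and hence belongs to $\cF(S)$. On this pattern, the repair gates in $\cF(S)$ thus apply $\prod_jV_{X_j}$. The supports $X_j^{+\kappa s'}$ of the factors are disjoint by the choice of $\lambda$. We expand $A_f$ into at most $d^{2n_2}$ Weyl operators and apply~\eqref{eq:erasure} to one component after another. This gives
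\[
 \Bigl\|(I-P)\prod_jV_{X_j}\,A_fP\Bigr\|\le d^{2n_2}n_1e^{-s'}.
\]
Summing over $f$ and adding~\eqref{eq:replace}, we bound the left-hand side of~\eqref{eq:weylcase} by
\[
 m2^me^{-m^2/3}+(2d^2)^{n_2}n_1e^{-n_2^2}.
\]
Since $n_2\ge\max\{m,n_1\}$, this is at most $d^{-2m}e^{-m}$ for $m\ge s_0$.
\end{proof}

Lemmas~\ref{lem:erasure} and~\ref{lem:finite} supply the hypotheses of Theorem~\ref{th:abstract}, and we arrive at the main result.

\begin{theorem}\label{th:main}
Let $\Lambda$ satisfy~\eqref{eq:growth}, let $H$ and $P$ satisfy~\eqref{eq:H},~\eqref{eq:gap}, and~\eqref{A0}, and let $b\ge1$. There are $c=c(D)>0$ and constants $p_*,R_*>0$, depending only on $\nu,D,d,\Delta,b$, such that the following holds. For every finite $R$ with $\min\{R,L\}\ge R_*$, one circuit $\cD_R$ of range at most $R$ achieves~\eqref{eq:main} for all $(b,p)$-noises with $p\le p_*$. In particular,
\[
 \|\cD_R(\cN(\rho))-\rho\|_1\le n\exp\bigl(-\min\{R,L\}^c\bigr)
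\]
for every state $\rho=P\rho P$, possibly entangled with a reference system.
\end{theorem}

\begin{example}
Consider a family of uniformly gapped Hamiltonians on $D$-dimensional tori of side length $N$. Suppose that the ground spaces are topologically ordered in the usual sense: for some $a>0$, operators supported in balls of radius $N^a$ act on them as scalars, up to a relative error $e^{-N^a}$. For large $N$, the hypotheses of Theorem~\ref{th:main} hold with $L=N^a/2$. Below a noise strength that is independent of $N$, the encoded quantum information can then be recovered with error $N^D\exp(-(N^a/2)^c)$. A circuit of range $O(\log^{1/c}N)$ suffices for any fixed inverse polynomial error. It is immaterial whether the phase is chiral, whether its excitations are Abelian, or whether they can move at all.
\end{example}

Some condition like~\eqref{A0} is unavoidable. If a single-site observable distinguishes two ground states, then weak dephasing in its eigenbasis leaks that distinction to the environment, and their superpositions cannot be restored.

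\section{Unique ground states under decoherence}\label{sec:unique}

If $H$ has a unique ground state $\Omega$, then~\eqref{A0} and the first condition in~\eqref{eq:gap} hold with $L=\infty$. Only the gap remains as a hypothesis. Two criteria have been proposed for a decohered state to retain the order of $\Omega$. One asks for quasi-local channels in both directions~\cite{CoserPG,SZH}. The other asks that the state should not become a mixture of short-range entangled states~\cite{ChenGrover}. Theorem~\ref{th:main} settles both for weak noise.

\begin{theorem}\label{th:phase}
Let $H$ be as in~\eqref{eq:H}, with a unique ground state $\Omega$ and gap at least $\Delta$. Let $\cN$ be a $(b,p)$-noise with $p\le p_*$, and let $\tau=\cN(\ket\Omega\bra\Omega)$. For $0<\varepsilon<1$ put $R=\max\{R_*,\log^{1/c}(n/\varepsilon)\}$.
\begin{enumerate}[(a)]
\item A circuit of range at most $R$ maps $\tau$ to within $\varepsilon$ of $\ket\Omega\bra\Omega$ in trace norm.
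\item Suppose that $\tau$ is within $\delta$ in trace norm of a convex combination of states, each prepared from a product state by a circuit of range at most $r$. Then a circuit of range at most $r+R$ prepares from a product state a state $\tau'$ with $\bra\Omega\tau'\ket\Omega\ge1-(\varepsilon+\delta)/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is Theorem~\ref{th:main} with $L=\infty$. For (b), let $\sum_ip_i\tau_i$ be the convex combination. Channels do not increase the trace distance, so $\sum_ip_i\cD_R(\tau_i)$ is within $\varepsilon+\delta$ of $\ket\Omega\bra\Omega$. Therefore $\sum_ip_i\bra\Omega\cD_R(\tau_i)\ket\Omega\ge1-(\varepsilon+\delta)/2$, and we may take $\tau'=\cD_R(\tau_i)$ for a suitable $i$.
\end{proof}

By (a), the states $\Omega$ and $\tau$ are connected in both directions by channels of polylogarithmic range, the forward channel being the noise itself. By (b), any lower bound on the range needed to prepare $\Omega$ approximately carries over to $\tau$, up to a polylogarithmic loss. This remains so even if the preparation of $\tau$ may use unlimited shared randomness.

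\section{Conclusions}

A spectral gap and local indistinguishability suffice for a positive error threshold with a quasi-local recovery, on every lattice of polynomial growth. In particular, every unique gapped ground state of a finite-range Hamiltonian stays in its mixed-state phase under weak local noise. The threshold is uniform over all Hamiltonians with given geometry, local dimension, interaction strength, and gap.

The constants we obtain are far from those of decoders designed for a particular code, and the error decays only as a stretched exponential in the range. The recovery gates act on polylogarithmically many qudits, so a generic decomposition into elementary gates has quasi-polynomial size. We have not shown that the decohered state has a finite Markov length, which is a stronger property than recoverability. It also remains open whether the gap alone permits a threshold when the recovery operations are themselves faulty.

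\end{document}
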